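\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\diff}{\mathrm d}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The ergodic hypothesis for point vortices]{Non-resonant circles and the ergodic hypothesis for point vortices in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that three or more point vortices with arbitrary circulations in a smoothly bounded planar domain have invariant tori of positive measure on every energy level. Thus Onsager's ergodic hypothesis fails in every such domain and at every energy. For identical vortices we allow rough domains, and we show that the tori fill a fraction of the high-energy region that stays bounded away from zero. The twist condition comes from an area argument of Asselle and Benedetti, applied to the Robin function.
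\end{abstract}

\maketitle

\section{Introduction}
\subsection{The setting}
Let $\Omega\subset\R^2=\C$ be a bounded domain. We always assume that $\Omega$ is \emph{regular}, meaning that the Dirichlet problem is solvable for all continuous boundary data. Simply connected domains and domains with smooth boundary are regular. We write the Dirichlet Green function of $\Omega$ as
\[
G(z,w)=-\frac1{2\pi}\log|z-w|+g(z,w)
\]
and call $R(z):=g(z,z)$ the Robin function. Given $N\geq2$ non-zero real numbers $\Gamma_1,\dots,\Gamma_N$, the circulations, the motion of point vortices at distinct positions $z_i=x_i+\mathrm iy_i\in\Omega$ is governed by
\begin{equation}\label{e:vortex}
\Gamma_i\dot x_i=\frac{\p H}{\p y_i},\qquad \Gamma_i\dot y_i=-\frac{\p H}{\p x_i},\qquad
H=\sum_{i<j}\Gamma_i\Gamma_jG(z_i,z_j)+\frac12\sum_i\Gamma_i^2R(z_i).
\end{equation}
This is a Hamiltonian system for the symplectic form $\sigma=\sum_i\Gamma_i\,\diff x_i\wedge\diff y_i$, see \cite{Lin,MP}. It preserves the microcanonical measure on the regular part of each level $H^{-1}(E)$, which is the hypersurface measure divided by $|\nabla H|$.

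Onsager \cite{Ons} observed that the phase space of \eqref{e:vortex} has finite volume when $\Omega$ is bounded. He concluded that high energies correspond to negative temperatures, and he explained in this way the large vortices seen in two-dimensional flows. The passage from dynamics to statistics rests on his \emph{ergodic hypothesis}: the flow on $H^{-1}(E)$ is ergodic for the microcanonical measure. We refer to \cite{ESp,ESr} for a discussion. In this paper we ask whether the hypothesis holds for some domain, some circulations and some energy. The obstruction we shall find is the following.

\begin{dfn}
An \emph{invariant torus} of a Hamiltonian system with $n$ degrees of freedom is a smoothly embedded $n$-torus on which the flow is smoothly conjugate to a linear flow with dense orbits. A number $E$ is a \emph{KAM energy} if the level of energy $E$ contains a union of invariant tori of positive microcanonical measure.
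\end{dfn}

\begin{rmk}\label{r:erg}
At a KAM energy the flow \eqref{e:vortex} is not ergodic, not even after restriction to a connected component of the level in which the tori have positive measure. Indeed, ergodicity would make almost every orbit dense, whereas the tori have dimension $N<2N-1$.\qed
\end{rmk}

\subsection{The results}
Our main theorem needs no hypothesis on the shape of the domain, on the circulations or on the energy.

\begin{thm}\label{t:main}
Let $\Omega$ have smooth boundary, let $N\geq3$, and let $\Gamma_1,\dots,\Gamma_N$ be any non-zero circulations. Then every $E\in\R$ is a KAM energy of \eqref{e:vortex}.
\end{thm}

If the total circulation does not vanish, we can also treat rough domains.

\begin{thm}\label{t:main2}
Let $\Omega$ be regular and let $\sum_i\Gamma_i\neq0$.
\begin{enumerate}[(i)]
\item If two circulations have the same sign, then every sufficiently large $E$ is a KAM energy.
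\item If $\Gamma_i=\pm1$ for all $i$ and both signs occur, then every $E\in\R$ is a KAM energy.
\end{enumerate}
\end{thm}

One might expect the tori to become negligible in the regime that Onsager had in mind. For a fixed number of identical vortices they do not.

\begin{thm}\label{t:main3}
Let $\Omega$ be regular and let $\Gamma_1=\dots=\Gamma_N=1$. There is a constant $c=c(\Omega,N)>0$ such that, for all sufficiently large $E$, invariant tori fill at least the fraction $c$ of the volume of $\{H\geq E\}$.
\end{thm}

On our tori the vortices form a tight cluster, which drifts slowly along a level circle of $R$. In Theorem~\ref{t:main} one vortex is left out of the cluster and runs along the boundary. A tight pair of equal sign has large positive energy and a vortex near the boundary has large negative energy. By balancing the two we reach every level.

Two difficulties arise. The first is that KAM theory requires a twist condition on the drift, while $R$ is not explicit. Asselle and Benedetti \cite{AB} met the same problem for the drift of a charge in a strong magnetic field, and we use their key idea. A family of level circles with constant period, on a surface of finite area, must close up at a non-degenerate extremum. Therefore the absence of twist determines the topology of the surface. On a fixed energy level the relevant condition turns out to be $T'\neq\kappa T$, where $T$ is the period of the drift and $\kappa$ depends on the circulations. Their argument, combined with Koebe's theorem, provides such a circle unless $0<\kappa\leq2\pi$. The vortex problem never produces these values of $\kappa$.

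The second difficulty is that the energy balance ties the time scales to each other. We cannot send them to infinity one at a time, and some of them may be comparable. Theorem~\ref{t:scales} deals with any number of time scales, provided that they are bounded by a power of the inverse size of the perturbation.

\begin{rmk}
For $N=2$ and smooth boundary, our proof shows that all sufficiently negative energies are KAM energies. Intermediate energies of two vortices are not covered. Moreover, we have no lower bound for the constant in Theorem~\ref{t:main3} that is uniform in $N$. So our results do not exclude weaker forms of the hypothesis which only concern the limit $N\to\infty$.\qed
\end{rmk}

We close the introduction with a comparison with earlier work. Theorem~\ref{t:main} and Remark~\ref{r:erg} give the following answer to our question.

\begin{cor}
For $N\geq3$ vortices in a bounded domain with smooth boundary, the ergodic hypothesis is false on every energy level.\qed
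\end{cor}

The closest result is due to Khanin \cite{Kha}, who found quasi-periodic motions of positive measure for vortices in the whole plane by an induction on well separated scales, see also \cite{CF,Lim}. The idea of hierarchical clusters is his. In the plane the center of the cluster does not move, so that the twist of the drift is not an issue. In compact geometries ergodicity has been tested numerically, with evidence both against it \cite{WM} and in favor of the microcanonical predictions \cite{EA}. We know of no earlier proof of non-ergodicity for a general bounded domain, or of a result covering all energies.

The motions we perturb have been used to construct periodic solutions. Clusters near critical points of $R$ appear in \cite{BD}, pairs following a level line of $R$ in \cite{BS}, and vortices running along the boundary in \cite{BDG}. Families of periodic orbits have measure zero, so these results do not bear on ergodicity. Finally, KAM theory with several time scales goes back to Arnold \cite{Arn}, see also \cite{HLY}. In these works the perturbation is smaller than all the scales. Ours need not be, and we first reduce it by a normal form.

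\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{s:circles} is about the Robin function. Its main result, Lemma~\ref{l:main}, produces non-resonant circles.
\item Section~\ref{s:kam} contains the KAM theorem with several time scales.
\item Section~\ref{s:vortex} puts \eqref{e:vortex} in normal form and proves Theorems~\ref{t:main} and~\ref{t:main2}.
\item Section~\ref{s:high} proves Theorem~\ref{t:main3}.
\item Section~\ref{s:rest} treats circulation around holes and describes the case left open.
\end{itemize}

\section{Non-resonant circles for the Robin function}\label{s:circles}

\subsection{Orbit cylinders}
Let $F$ be a smooth proper function on a surface $\Sigma$ without boundary. A \emph{circle} of $F$ at level $c$ is a connected component of $F^{-1}(c)$ containing no critical point. Every circle $L_{c_0}$ belongs to a unique maximal smooth family of circles $L_c$, $c\in(c_-,c_+)$, called its \emph{orbit cylinder}. An area form $\mu$ turns $L_c$ into a periodic orbit of the Hamiltonian flow of $F$, and we denote its period by $T(c)$. We shall use the following result from \cite[Section 2]{AB}.

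\begin{lem}[Asselle--Benedetti]\label{l:AB}
Assume that $(\Sigma,\mu)$ has finite area.
\begin{enumerate}
\item The part of the cylinder between $L_{c_1}$ and $L_{c_2}$, $c_1<c_2$, has area $\int_{c_1}^{c_2}T(c)\,\diff c$.
\item If $T$ is constant on $[c_0,c_+)$, then $c_+<\infty$, and the circles $L_c$, $c>c_0$, together with a non-degenerate local maximum point of $F$ form an embedded open disc. If $T$ is constant on $(c_-,c_0]$, the analogous statement holds with a local minimum point.
\end{enumerate}
\end{lem}

\subsection{The Robin function near the boundary}
Let $m_z$ be the harmonic measure of $\Omega$ seen from $z$. Then
\[
g(z,w)=\frac1{2\pi}\int_{\p\Omega}\log|\zeta-w|\,\diff m_z(\zeta).
\]
Hence $g$ is bounded from above. Since $\Omega$ is regular, $m_z$ converges weakly to the Dirac mass at $\zeta_0$ as $z\to\zeta_0\in\p\Omega$, and so $R(z)\to-\infty$. Thus $R$ is proper. If $\Omega$ is simply connected and $\phi$ is a Riemann map onto the unit disc, then
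\begin{equation}\label{e:koebe}
e^{2\pi R(z)}=\frac{1-|\phi(z)|^2}{|\phi'(z)|}\leq4\dist(z,\p\Omega),
\end{equation}
where the inequality is Koebe's theorem \cite{Pom}.

\begin{lem}\label{l:boundary}
Let $\p\Omega$ be smooth and let $d$ be the distance from its outer component. Then $R-\frac1{2\pi}\log(2d)$ extends smoothly to that component and vanishes there.
\end{lem}
\begin{proof}
Let $\tilde\Omega\supset\Omega$ be the simply connected domain enclosed by the outer component. Its Riemann map $\phi$ extends to a diffeomorphism of the closures \cite{Pom}. So $(1-|\phi|^2)/(2d|\phi'|)$ is smooth up to the boundary, where it equals $1$. By \eqref{e:koebe} this proves the lemma for $\tilde\Omega$.

Now transport the difference of the Green functions of $\Omega$ and $\tilde\Omega$ by $\phi$, and let both variables lie in a collar of the unit circle. The difference is bounded by the maximum principle and harmonic in each variable. It vanishes when one of the variables is on the circle. By reflection it extends to a bounded separately harmonic function, which is smooth. Hence the difference of the Robin functions is smooth up to the outer component and vanishes there.
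\end{proof}

\subsection{Non-resonant circles}
From now on periods are computed with the Euclidean area form. A circle at level $c$ is called \emph{$\kappa$-non-resonant} if $T'(c)\neq\kappa T(c)$. For $\kappa=0$ this is the notion introduced in \cite{AB}.

\begin{lem}\label{l:main}
Let $F:\Omega\to\R$ be a smooth function such that $F-R$ is bounded, and let $\kappa\in\R\setminus(0,2\pi]$. Then $F$ has a $\kappa$-non-resonant circle.
\end{lem}
\begin{proof}
The function $F$ is proper and bounded from above. By Sard's theorem it has a circle. Let $L_c$, $c\in(c_-,c_+)$, be its orbit cylinder, and suppose that $T'=\kappa T$ on $(c_-,c_+)$. Then $T(c)=T_0e^{\kappa c}$ with $T_0>0$.

Given $c_*\in\R$, choose a smooth, positive and bounded function $\chi$ on $(-\infty,\max F]$ such that $\chi(c)=e^{-\kappa c}$ for $c\geq c_*$. The form $\chi(F)\,\diff x\wedge\diff y$ has finite area. For this form the period of $L_c$ is $\chi(c)T(c)$, which equals $T_0$ when $c\geq c_*$. By Lemma~\ref{l:AB}(2), the upper end of the cylinder closes up at a maximum point $z_+$. If $c_-$ were finite, we could take $c_*<c_-$ and close up the lower end as well. This would give an embedded sphere in $\Omega$, which is impossible. Therefore $c_-=-\infty$.

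The set $U:=\{z_+\}\cup\bigcup_cL_c$ is an open disc. It is also closed in $\Omega$, because $U\cap\{F\geq c\}$ is compact for every $c$. Hence $\Omega=U$ is simply connected, and Lemma~\ref{l:AB}(1) gives
\[
\mathrm{area}\{F<c\}=T_0\int_{-\infty}^ce^{\kappa s}\,\diff s\qquad\text{for }c<c_+.
\]
The left-hand side is finite, so that $\kappa>0$. By \eqref{e:koebe}, the set $\{F<c\}$ contains all points of $\Omega$ whose distance from $\p\Omega$ is less than a fixed multiple of $e^{2\pi c}$. For small $\delta$, the points at distance less than $\delta$ from $\p\Omega$ cover an area at least proportional to $\delta$. To see this, follow parallel rays from a fixed segment in $\Omega$ until they first meet $\p\Omega$, and keep the last piece of length $\delta$ of each ray. It follows that $e^{(\kappa-2\pi)c}$ is bounded away from zero as $c\to-\infty$. So $0<\kappa\leq2\pi$, contrary to our assumption.
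\end{proof}

\section{The KAM theorem: Several time scales}\label{s:kam}

We write $\T=\R/\Z$, and $B_r$ is the open ball of radius $r$ about the origin. A family of functions is $O(\epsilon)$ if \emph{each} of its $C^r$-norms is at most $C_r\epsilon$.

\subsection{The classical theorem}
We need the following case of P\"oschel's theorem on integrability over Cantor sets \cite[Theorem A and its corollaries]{Poe}.

\begin{thm}[P\"oschel]\label{t:kam}
Given $n\geq2$ and $r,\Lambda>0$, there are $\ell\in\mathbb N$ and $\delta>0$ with the following property. Let
\[
K(y,\psi)=\varpi\cdot y+\tfrac12Qy\cdot y+P(y,\psi)
\]
be a smooth Hamiltonian on $(B_r\times\T^n,\diff y\wedge\diff\psi)$, where $\varpi\in\R^n$, the matrix $Q$ is symmetric, $\|Q\|,\|Q^{-1}\|\leq\Lambda$ and $\|P\|_{C^\ell}\leq\delta$. Then there are a smooth symplectic embedding $\Psi:B_{r/2}\times\T^n\to B_r\times\T^n$, a compact set $\CC_0\subset B_{r/2}$ of at least half the measure of $B_{r/2}$, and a smooth function $h_0$ on $B_{r/2}$ with invertible Hessian, such that $K\circ\Psi-h_0$ vanishes to infinite order on $\CC_0\times\T^n$ and $\nabla h_0$ is Diophantine on $\CC_0$.
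\end{thm}

In particular, $\Psi(\CC_0\times\T^n)$ is a union of invariant tori. Note that $\delta$ does not depend on $\varpi$. The smallness condition involves only the Diophantine constant and the bounds on $Q$, and the measure of the non-Diophantine vectors in a ball is estimated independently of the center of the ball.

\begin{rmk}\label{r:tori}
We shall move invariant tori around in two ways. First, a smooth time change of a Diophantine linear flow is smoothly conjugate to a linear flow with dense orbits. Second, let $\iota$ be an immersion of $\T^n$ which sends a linear flow with dense orbits to a given flow. The relation $\iota(a)=\iota(b)$ is closed and invariant under the linear flow, hence under all translations. Its classes are therefore the cosets of a finite subgroup, and the image of $\iota$ is again an invariant torus.\qed
\end{rmk}

\subsection{A normal form}
Let $D\subset\R^n$ be open, with $n\geq2$, and let $\CC\subset D$ be compact. Let $h:D\to\R$ and $f:D\times\T^n\to\R$ be smooth, with $f$ vanishing to infinite order on $\CC\times\T^n$. We consider symplectic forms and Hamiltonians on $D\times\T^n$ depending on a small parameter $\eta>0$ and satisfying
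\begin{equation}\label{e:family}
\sigma_\eta=\sum_{j=1}^n\frac1{M_j}\,\diff\rho_j\wedge\diff\theta_j,\qquad H_\eta=h(\rho)+f(\rho,\theta)+O(\eta),\qquad 1\leq M_j\leq\eta^{-A}.
\end{equation}
Here the $M_j$ are integers depending on $\eta$, and $A$ is fixed. The unperturbed frequencies are $M_j\p_jh$. We write $Mk:=(M_1k_1,\dots,M_nk_n)$ and use the Diophantine condition
\begin{equation}\label{e:dioph}
|\omega\cdot Mk|\geq\gamma\,|Mk|\,|k|^{-n-1}\qquad\forall\,k\in\Z^n\setminus\{0\}.
\end{equation}
Each $k$ excludes a slab of width $2\gamma|k|^{-n-1}$. Hence the vectors $\omega$ violating \eqref{e:dioph} have measure at most $C\gamma$ in any fixed ball, and also in the unit sphere, \emph{with $C$ independent of $M$}.

\begin{lem}\label{l:nf}
Fix $\gamma>0$ and $\ell\in\mathbb N$, and put $\lambda:=\eta^{1/3}$. Let $\rho^0\in\CC$ be such that $\omega:=\nabla h(\rho^0)$ satisfies \eqref{e:dioph}, and put $Q:=\Hess h(\rho^0)$. For small $\eta$ there is a map
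\[
\Phi:B_3\times\T^n\to(\rho^0+\lambda B_4)\times\T^n,
\]
which is an embedding followed by the covering $(\rho,\varphi)\mapsto(\rho,M\varphi)$, such that $\Phi^*\sigma_\eta=\lambda\,\diff y\wedge\diff\psi$ and
\begin{equation}\label{e:nf}
\lambda^{-2}\big(H_\eta\circ\Phi-h(\rho^0)\big)=\lambda^{-1}\omega\cdot y+\tfrac12Qy\cdot y+P,\qquad\|P\|_{C^\ell}\leq C\lambda.
\end{equation}
The constant $C$ and the threshold for $\eta$ are independent of $\rho^0$.
\end{lem}
\begin{proof}
By Taylor's formula, on $B_4\times\T^n$ we have
\[
\lambda^{-2}\big(H_\eta(\rho^0+\lambda y,\theta)-h(\rho^0)\big)=\lambda^{-1}\omega\cdot y+q(y,\theta),\qquad q=\tfrac12Qy\cdot y+O(\lambda).
\]
For a function $p=\sum_k\hat p_k(y)e^{2\pi\mathrm ik\cdot\theta}$ we set
\[
\mathcal Sp:=\sum_{k\neq0}\frac{\hat p_k\,e^{2\pi\mathrm ik\cdot\theta}}{2\pi\mathrm i\,\omega\cdot Mk},\qquad
\mathcal Dp:=\big(M_j\p_{\theta_j}\mathcal Sp\big)_{j}=\sum_{k\neq0}\frac{Mk}{\omega\cdot Mk}\,\hat p_k\,e^{2\pi\mathrm ik\cdot\theta}.
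\]
Then $\omega\cdot\mathcal Dp=p-\hat p_0$. By \eqref{e:dioph},
\begin{equation}\label{e:loss}
\|\mathcal Sp\|_{C^r}+\|\mathcal Dp\|_{C^r}\leq C_r\|p\|_{C^{r+2n+2}},
\end{equation}
where $C_r$ does not depend on $M$. On $B_3\times\T^n$ we define
\[
u_0:=0,\qquad p_i(y,\theta):=q\big(y+u_i(y,\theta),\theta\big),\qquad u_{i+1}:=-\lambda\mathcal Dp_i.
\]
Since $\mathcal D$ annihilates functions of $y$, we have $u_1=O(\lambda^2)$. By induction, \eqref{e:loss} gives $u_{i+1}-u_i=O(\lambda^{i+2})$. Fix a large $i$ and put $u:=u_{i+1}$. Then
\begin{equation}\label{e:HJ}
\lambda^{-1}\omega\cdot(y+u)+q(y+u,\theta)=\lambda^{-1}\omega\cdot y+\bar q(y)+(p_{i+1}-p_i),
\end{equation}
where $\bar q=\frac12Qy\cdot y+O(\lambda)$ is the average of $p_i$ in $\theta$, and $p_{i+1}-p_i=O(\lambda^{i+2})$.

Now let $\chi(y,\varphi):=-\lambda(\mathcal Sp_i)(y,M\varphi)$, so that $\p_\varphi\chi=u(y,M\varphi)$. The mixed derivative $\p_y\p_\varphi\chi=(\p_yu)(y,M\varphi)$ is bounded by $C\lambda^2$ in the supremum norm. Hence $(y,\varphi)\mapsto(y,\psi)$, with $\psi:=\varphi+\p_y\chi$, is a diffeomorphism of $B_3\times\T^n$. For the same reason $(y,\varphi)\mapsto(y+\p_\varphi\chi,\varphi)$ is an embedding. We define
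\[
\Phi(y,\psi):=\big(\rho^0+\lambda(y+\p_\varphi\chi),M\varphi\big).
\]
The identity $\diff(y+\p_\varphi\chi)\wedge\diff\varphi=\diff y\wedge\diff\psi$ gives the formula for $\Phi^*\sigma_\eta$.

It remains to express the last term of \eqref{e:HJ} in the variables $(y,\psi)$. Since $M_j\leq\lambda^{-3A}$, the derivatives of $(y,\psi)\mapsto(y,M\varphi)$ up to order $\ell$ are bounded by a constant times a negative power of $\lambda$. The exponent depends only on $A$ and $\ell$, and not on $i$. So, for $i$ large enough, that term has $C^\ell$-norm at most $C\lambda$ in the new variables.
\end{proof}

\subsection{Invariant tori}
A point $\rho^*\in D$ is \emph{isoenergetically non-degenerate} if $\nabla h(\rho^*)\neq0$ and the quadratic form $\Hess h(\rho^*)$ is non-degenerate on $\nabla h(\rho^*)^\perp$. Equivalently, $\nabla h/|\nabla h|$ is a local diffeomorphism at $\rho^*$ from the level set of $h$ to the unit sphere.

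\begin{thm}\label{t:scales}
Let $(\sigma_\eta,H_\eta)$ be as in \eqref{e:family}.
\begin{enumerate}
\item If $f=0$ and $\rho^*$ is isoenergetically non-degenerate, then $h(\rho^*)$ is a KAM energy of $H_\eta$ for all small $\eta$.
\item If $\CC$ has positive measure and $\Hess h$ is invertible on $\CC$, then there is $c>0$ such that, for all small $\eta$, the invariant tori of $H_\eta$ fill a set of measure at least $c$ with respect to $\diff\rho\,\diff\theta$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Take for $\CC$ a small closed ball about $\rho^*$, all of whose points are isoenergetically non-degenerate. By the measure estimate following \eqref{e:dioph}, there is $\gamma>0$ such that for every $\eta$ we can find $\rho^0\in\CC$ with $h(\rho^0)=h(\rho^*)$ and with $\omega=\nabla h(\rho^0)$ satisfying \eqref{e:dioph}. We apply Lemma~\ref{l:nf} and study the zero level of \eqref{e:nf} by the usual isoenergetic reduction.

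Renumber the variables so that $|\omega_n|$ is maximal, and write $y=(y',y_n)$ and $a:=\omega'/\omega_n$. Let $Q'$ be the symmetric matrix of the quadratic form
\[
y'\mapsto\omega_n^{-1}Q\hat y\cdot\hat y,\qquad\hat y:=(y',-a\cdot y')\in\omega^\perp.
\]
Both $Q'$ and its inverse are bounded uniformly in $\eta$. By the implicit function theorem, over $|y'|<1/n$ the zero level of \eqref{e:nf} is the zero level of a function
\[
K=y_n+a\cdot y'+\lambda\big(\tfrac12Q'y'\cdot y'+P'(y',\psi)\big),\qquad\|P'\|_{C^\ell}\leq C\lambda.
\]
On $B_{1/n}\times\T^n$ consider
\[
\hat K:=\lambda^{-1}K+\tfrac12K^2=\lambda^{-1}(y_n+a\cdot y')+\tfrac12Q'y'\cdot y'+\tfrac12(y_n+a\cdot y')^2+\hat P,
\]
where $\|\hat P\|_{C^\ell}\leq C\lambda$. The quadratic part is uniformly non-degenerate, so Theorem~\ref{t:kam} applies for small $\eta$. Since $\hat K$ is a strictly increasing function of $K$, each of the resulting tori lies in a level of $K$ and is invariant under the flow of $K$. By Fubini's theorem, the tori have positive measure in some level of $K$. A translation in $y_n$ is symplectic and takes this level into $\{K=0\}$. There the flow of \eqref{e:nf} is a time change of the flow of $K$. We conclude by applying $\Phi$ and Remark~\ref{r:tori}.

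(2) The map $\nabla h$ is a local diffeomorphism near $\CC$. So for a small $\gamma$, independent of $\eta$, the points of $\CC$ at which $\nabla h$ satisfies \eqref{e:dioph} make up at least half of its measure. A maximal $8\lambda$-separated set of such points has at least $c_1\lambda^{-n}$ elements. At each of them we apply Lemma~\ref{l:nf} and then Theorem~\ref{t:kam} with $r=3$. The covering $\varphi\mapsto M\varphi$ does not decrease the Haar measure of a set. Hence we obtain tori of measure at least $c_2\lambda^n$ in each of the disjoint sets $(\rho^0+\lambda B_4)\times\T^n$.
\end{proof}

\section{Applications to vortex systems via the normal form of a cluster}\label{s:vortex}

We gather the first $m$ vortices in a cluster. Either $m=N$, or $m=N-1$ and $\p\Omega$ is smooth. In the second case we call $z_N$ the \emph{boundary vortex}. We put
\[
S_j:=\Gamma_1+\dots+\Gamma_j,\qquad S:=S_m,\qquad V_j:=\sum_{i<k\leq j}\Gamma_i\Gamma_k=\sum_{k=2}^j\Gamma_kS_{k-1},
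\]
and we call the numbering of the vortices \emph{admissible} if $S_j\neq0$ for all $j\leq m$. For $2\leq j\leq m$ we define
\[
c_j:=-\frac{\Gamma_jS_{j-1}}{4\pi},\qquad W_j:=V_j.
\]
For the boundary vortex we define instead $c_N:=\Gamma_N^2/4\pi$ and $W_N:=-\Gamma_N^2$. If the numbering is admissible, none of the $c_j$ vanishes.

\subsection{The normal form}
Fix an admissible numbering and positive numbers $\delta_2,\dots,\delta_N$. Put $a_j:=\delta_j+\dots+\delta_m$ for $2\leq j\leq m$, and $a_N:=\delta_N$ for the boundary vortex. Summation by parts gives
\[
w:=-\sum_{j=2}^Nc_ja_j=\frac1{4\pi}\sum_{j=2}^N\delta_jW_j.
\]
For a fixed $b\in\R$ and a large real parameter $t$ we set
\[
M_1:=1,\qquad M_2:=\lceil e^{a_2t+b}\rceil,\qquad M_j:=\lceil e^{a_jt}\rceil\quad(j\geq3),\qquad\eta:=e^{-\frac t2\min_j\delta_j}.
\]
Then $M_j\leq\eta^{-A}$ for some $A$ independent of $t$.

\begin{lem}\label{l:cluster}
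Let $L$ be a circle of $R$. There are a neighborhood $D$ of $\rho^*:=(1,\dots,1)\in\R^N$ and, for large $t$, an embedding of $D\times\T^N$ into the phase space in which
\[
\sigma=\sum_{j=1}^N\frac1{M_j}\,\diff\rho_j\wedge\diff\theta_j,\qquad
H=h_1(\rho_1)+\sum_{j=2}^Nc_j\log\rho_j+E_*-c_2b+wt+O(\eta).
\]
The constant $E_*$ and the function $h_1$ are independent of $t$ and $b$. Moreover
\begin{equation}\label{e:h1}
h_1'(1)\neq0,\qquad\frac{h_1''(1)}{h_1'(1)^2}=-\frac2{S^2}\,\frac{T'}{T},
\end{equation}
where $T$ and $T'$ are evaluated at $L$.
\end{lem}
\begin{proof}
Write $\diff A$ for the Euclidean area form. We use the Jacobi coordinates
\[
Z_j:=\frac1{S_j}\sum_{i\leq j}\Gamma_iz_i,\qquad Z:=Z_m,\qquad\xi_j:=z_j-Z_{j-1}\quad(2\leq j\leq m).
\]
They satisfy
\[
\sum_{i\leq m}\Gamma_i\,\diff A(z_i)=S\,\diff A(Z)+\sum_{j=2}^m\mu_j\,\diff A(\xi_j),\qquad\mu_j:=\frac{\Gamma_jS_{j-1}}{S_j}.
\]

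For $Z$ we take action-angle coordinates $(\rho_1,\theta_1)$ of $R$ near $L=\{\rho_1=1\}$, with $S\,\diff A=\diff\rho_1\wedge\diff\theta_1$. We let $h_1:=\frac12S^2R$, regarded as a function of $\rho_1$. By Lemma~\ref{l:AB}(1) we have $|\diff\rho_1/\diff R|=|S|T$. Hence $|h_1'|=|S|/2T$, and differentiation gives \eqref{e:h1}.

For $2\leq j\leq m$ we put
\[
\xi_j=\Big(\frac{\rho_j}{\pi|\mu_j|M_j}\Big)^{1/2}e^{2\pi\mathrm i\,\mathrm{sign}(\mu_j)\theta_j},
\]
so that $\mu_j\,\diff A(\xi_j)=M_j^{-1}\diff\rho_j\wedge\diff\theta_j$. If $i<j\leq m$, then $z_j-z_i-\xi_j$ is a fixed linear combination of the $\xi_k$ with $k<j$. For these $k$ we have $\xi_k/\xi_j=O(\eta)$. Also $z_i=Z+O(\eta)$ for $i\leq m$. Therefore the energy of the cluster is
\[
-\frac1{2\pi}\sum_{i<j\leq m}\Gamma_i\Gamma_j\log|z_i-z_j|+\frac12\sum_{i,j\leq m}\Gamma_i\Gamma_jg(z_i,z_j)
=\sum_{j=2}^mc_j\log|\xi_j|^2+h_1(\rho_1)+O(\eta),
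\]
and $\log|\xi_j|^2=\log\rho_j-\log M_j$ up to a constant.

We turn to the boundary vortex. Let $l$ be the length of the outer component of $\p\Omega$, let $s$ be its arc length and let $k(s)$ be its curvature. In the collar coordinates $(s,d)$ the area element is $(1-k(s)d)\,\diff s\,\diff d$. We put
\[
\rho_N=M_N|\Gamma_N|\,l\,\big(d-\tfrac12k(s)d^2\big),\qquad\theta_N=\pm s/l,
\]
with the sign for which $\Gamma_N\diff A(z_N)=M_N^{-1}\diff\rho_N\wedge\diff\theta_N$. A function that is smooth up to the outer component and vanishes there is $O(1/M_N)$ in these coordinates. This applies to $G(z_i,z_N)$ for $i\leq m$, since the cluster stays in a compact subset of $\Omega$. By Lemma~\ref{l:boundary}, the boundary vortex thus contributes
\[
c_N(\log\rho_N-\log M_N)+\mathrm{const}+O(\eta)
\]
to the energy. Finally, $-\sum_{j\geq2}c_j\log M_j=wt-c_2b+O(\eta)$.
\end{proof}

\subsection{The twist condition}
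We now choose the circle $L$.

\begin{lem}\label{l:twist}
There is a circle $L$ of $R$ for which $\rho^*$ is an isoenergetically non-degenerate point of $h:=h_1(\rho_1)+\sum_{j\geq2}c_j\log\rho_j$.
\end{lem}
\begin{proof}
At $\rho^*$ we have $\nabla h=(h_1',c_2,\dots,c_N)$ and $\Hess h=\mathrm{diag}(h_1'',-c_2,\dots,-c_N)$. Degeneracy means that $(\Hess h)v=\tau\nabla h$ for some $\tau\in\R$ and some non-zero $v\in\nabla h^\perp$. These equations read
\[
v_j=-\tau\quad(j\geq2),\qquad h_1''v_1=\tau h_1',\qquad h_1'v_1=\tau\sum_{j\geq2}c_j.
\]
They force $\tau\neq0$ and $h_1''\sum_{j\geq2}c_j=(h_1')^2$. By \eqref{e:h1}, this is the equation
\begin{equation}\label{e:res}
WT'=2\pi S^2T,\qquad W:=-4\pi\sum_{j\geq2}c_j.
\end{equation}
Here $W=V_m$ if $m=N$, and $W=V_m-\Gamma_N^2$ if $m=N-1$.

If $W=0$, no circle satisfies \eqref{e:res}. Otherwise we need a $\kappa$-non-resonant circle for $\kappa=2\pi S^2/W$. Since
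\[
W\leq V_m=\tfrac12\Big(S^2-\sum_{i\leq m}\Gamma_i^2\Big)<\tfrac12S^2,
\]
either $\kappa<0$ or $\kappa>4\pi$. In both cases Lemma~\ref{l:main} provides the circle.
\end{proof}

\begin{thm}\label{t:criterion}
Fix an admissible numbering.
\begin{enumerate}
\item If some $W_j$ is positive, then all sufficiently large energies are KAM energies. If some $W_j$ is negative, then all sufficiently negative energies are KAM energies.
\item If the $W_j$ take both signs, then every $E\in\R$ is a KAM energy.
\end{enumerate}
\end{thm}
\begin{proof}
Take $L$ from Lemma~\ref{l:twist}. By Lemma~\ref{l:cluster} and Theorem~\ref{t:scales}(1), for given $\delta_j$ and $b$ the number
\[
h(\rho^*)+E_*-c_2b+wt
\]
is a KAM energy for all large real $t$. In case (1) we choose the $\delta_j$ so that $w$ has the required sign, and we let $t$ vary. In case (2) we choose them so that $w=0$. Since $c_2\neq0$, we then reach any given $E$ by the choice of $b$.
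\end{proof}

\subsection{The choice of the cluster}
\begin{lem}\label{l:order}
A list of non-zero real numbers with non-zero sum, two of which have the same sign, can be ordered so that no partial sum vanishes and the first two entries have the same sign.
\end{lem}
\begin{proof}
We may assume that the sum is positive. If at least two entries are positive, we list the positive entries first, and all partial sums are positive. Otherwise exactly one entry is positive and at least two are negative. Then we list the negative entries first, and all partial sums but the last are negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We claim that one vortex can be removed so that the remaining circulations satisfy the assumptions of Lemma~\ref{l:order}. If $N=3$, we keep two vortices of the same sign. If $N\geq4$, two of the remaining vortices always have the same sign, and it suffices to remove a vortex with $\Gamma_i\neq\sum_j\Gamma_j$. There is one, since otherwise all circulations would be equal and $\Gamma_1=N\Gamma_1$.

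We take the removed vortex as the boundary vortex and order the others by Lemma~\ref{l:order}. The numbering is admissible, with $W_2=\Gamma_1\Gamma_2>0$ and $W_N=-\Gamma_N^2<0$. Theorem~\ref{t:criterion}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
We take $m=N$. For (i), Lemma~\ref{l:order} gives an admissible numbering with $W_2>0$, and we apply Theorem~\ref{t:criterion}(1).

For (ii), we may assume that the total circulation is positive, because changing all signs only reverses time. We list first the circulations $1,1,-1$, then the remaining positive ones, and then the remaining negative ones. All partial sums are positive, $W_2=1$ and $W_3=-1$. We apply Theorem~\ref{t:criterion}(2).
\end{proof}

\section{Identical vortices at high energy}\label{s:high}

In this section $\Gamma_i=1$ for all $i$, and we use the Jacobi coordinates $(Z,\xi)$ with $m=N$. The energy of the vortices in the whole plane,
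\[
H_0(\xi):=-\frac1{2\pi}\log\Delta,\qquad\Delta:=\prod_{i<j}|z_i-z_j|,
\]
depends only on $\xi\in\C^{N-1}$ and satisfies
\begin{equation}\label{e:scaling}
H_0(r\xi)=H_0(\xi)-\frac{N(N-1)}{4\pi}\log r.
\end{equation}
We first bound the volume of the high-energy region. The estimate is close to the familiar one for the partition function of the vortex gas, compare \cite{CLMP}.

\begin{lem}\label{l:volume}
There is $C>0$ such that $\vol\{H\geq E\}\leq Ce^{-8\pi E/N}$ for all $E$.
\end{lem}
\begin{proof}
Since $g$ is bounded from above, so is $H-H_0$. Moreover $Z$ ranges in a bounded set. By \eqref{e:scaling} it is enough to show that $\{H_0\geq0\}\subset\C^{N-1}$ has finite volume. In polar coordinates this volume is a multiple of the integral of $\Delta^{-4/N}$ over the unit sphere. So we must show that $\Delta^{-4/N}$ is locally integrable away from the total collision.

Near any other configuration, $\Delta$ is comparable to the product of the analogous expressions for the groups of coinciding points. Each group has $k<N$ points. The inequality between the arithmetic and the geometric mean gives
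\[
\prod_{i<j\leq k}|z_i-z_j|^{-4/N}\leq\frac1k\sum_{i\leq k}\ \prod_{j\leq k,\ j\neq i}|z_i-z_j|^{-2k/N},
\]
and the right-hand side is locally integrable because $2k/N<2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main3}]
We begin with a fixed family of tori for $H_0$, which recovers the result of \cite{Kha} in this case. In the coordinates $(\rho_j,\theta_j)_{j\geq2}$ of Lemma~\ref{l:cluster} we have
\[
H_0=\sum_{j\geq2}c_j\log\rho_j+\mathrm{const}+O(\eta),
\]
and the Hessian of the leading term is invertible. We fix one large value of $t$ and apply Lemma~\ref{l:nf} and Theorem~\ref{t:kam} at one point satisfying \eqref{e:dioph}. After rescaling the actions, we obtain a ball $B\subset\R^{N-1}$ and a symplectic immersion
\[
\Psi:(B\times\T^{N-1},\diff I\wedge\diff\vartheta)\to\Big(\C^{N-1},\sum_j\mu_j\,\diff A(\xi_j)\Big)
\]
with a bounded number of preimages, such that $H_0\circ\Psi=h_0(I)+f(I,\vartheta)$. Here $\Hess h_0$ is invertible, and $f$ vanishes to infinite order on $\CC_0\times\T^{N-1}$ for a compact set $\CC_0\subset B$ of positive measure. For $N=2$, polar coordinates give such a map directly. Shrinking $B$, we may assume that $\Psi$, $h_0$, $f$ and all their derivatives are bounded.

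By Lemma~\ref{l:main} with $\kappa=0$, the function $R$ has a circle $L$ with $T'\neq0$. We use the coordinates $(\rho_1,\theta_1)$ for $Z$ near $L$. By \eqref{e:h1}, $h_1''\neq0$ on a compact interval $J$ about $1$. For a large integer $M$ we put $\xi=M^{-1/2}\Psi(I,\vartheta)$. Then $\sigma=\diff\rho_1\wedge\diff\theta_1+M^{-1}\diff I\wedge\diff\vartheta$, and by \eqref{e:scaling}
\begin{equation}\label{e:high}
H=\frac{N(N-1)}{8\pi}\log M+h_1(\rho_1)+h_0(I)+f(I,\vartheta)+O(M^{-1/2}).
\end{equation}
Up to the additive constant, this is of the form \eqref{e:family} with $\eta=M^{-1/2}$ and $\CC=J\times\CC_0$. Theorem~\ref{t:scales}(2) gives invariant tori whose measure in the variables $(\rho_1,\theta_1,I,\vartheta)$ is bounded below independently of $M$. By Remark~\ref{r:tori}, their images are invariant tori of \eqref{e:vortex}, and they fill a volume of at least $c_1M^{-(N-1)}$.

By \eqref{e:high}, on these tori $H\geq\frac{N(N-1)}{8\pi}\log M-C_1$ with $C_1$ independent of $M$. Given a large $E$, let $M$ be the least integer for which this lower bound is at least $E$. Then $M^{-(N-1)}\geq c_2e^{-8\pi E/N}$, and the theorem follows from Lemma~\ref{l:volume}.
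\end{proof}

\section{The remaining cases}\label{s:rest}

If $\Omega$ is smooth and multiply connected, an ideal fluid keeps its circulation around each hole. The corresponding Hamiltonian is obtained from \eqref{e:vortex} by adding a term $q\big(\sum_i\Gamma_iu(z_i)\big)$. Here $u$ is the vector of harmonic measures of the inner boundary components and $q$ is a polynomial of degree two \cite{Lin}. Our three theorems remain true for this Hamiltonian. Indeed, $u$ is smooth up to the boundary and vanishes on the outer component. So the new term is bounded, and in the coordinates of Sections~\ref{s:vortex} and~\ref{s:high} it equals $q(Su(Z))+O(\eta)$. Its only effect is to replace $R$ by $F=R+2S^{-2}q(Su)$ in the definition of $h_1$, and Lemma~\ref{l:main} applies to $F$.

Smoothness of $\p\Omega$ was used only for the boundary vortex. We need that vortex when the total circulation vanishes, and also to lower the energy when all circulations have the same sign. In a rough domain the level circles of $R$ near the boundary are not controlled well enough for Lemma~\ref{l:cluster}. We expect this to be a limitation of the method.

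\begin{conj*}
Theorem~\ref{t:main} holds in every bounded regular domain.
\end{conj*}

\end{document}
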